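\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\def\RR{\mathbb{R}}
\def\eps{\varepsilon}
\def\pa{\partial}
\def\calE{\mathcal{E}}
\def\calS{\mathcal{S}}
\def\calT{\mathcal{T}}
\def\ee{\mathbf{e}}
\def\one{\mathbf{1}}

\begin{document}

\title{The diffusive limit of neutron transport in Lipschitz domains,\\ and the decomposition of its scattering operator}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We justify the diffusion approximation of steady neutron transport, with velocity-dependent in-flow data, in every bounded Lipschitz domain of $\RR^d$, $d\ge2$. The data only need to be square integrable. The solution obeys a Dahlberg-type estimate which is uniform in the mean free path $\eps$, and it converges to the harmonic function whose boundary values are given by Milne's problem. The optimal rate $\eps^{1/2}$ holds in all convex domains and all Lipschitz polyhedra, for bounded data of bounded variation. As for one cell of a well-balanced scheme, the scattering operator of the domain splits into a local reflection and a transmission of order $\eps$. We identify both parts in the limit. For bounded data, convergence extends to every planar domain enclosed by a rectifiable Jordan curve.
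\end{abstract}

\section{Introduction and background}

\subsection{General setup}

Let $\Omega\subset\RR^d$, $d\geq 2$, be a bounded domain with outer normal $n$. Let $V$ be the unit sphere, with normalized measure $dv$, and write $\bar f=\int_Vf\,dv$. The steady one-speed transport equation reads
\begin{equation}\label{eq:kin}
\eps\, v\cdot\nabla_x f^\eps+f^\eps-\overline{f^\eps}=0\ \mbox{ in }\Omega\times V,\qquad f^\eps=g\ \mbox{ on }\Gamma_-,
\end{equation}
where $\Gamma_\pm=\{(y,v)\in\pa\Omega\times V:\ \pm v\cdot n(y)>0\}$ carry the measure $d\xi=|v\cdot n|\,d\sigma\,dv$. As $\eps\to0$, one expects $f^\eps$ to approach a harmonic function. Its boundary value at $y$ should be the end state of a Knudsen layer in the tangent half-space (Milne's problem), namely
\begin{equation}\label{eq:beta}
\beta[g](y)=\int_{v\cdot n(y)<0}W(|v\cdot n|)\,g(y,v)\,|v\cdot n|\,dv .
\end{equation}
The bounded weight $W$ is a multiple of Chandrasekhar's $H$-function \cite{Ch}; see Proposition \ref{prop:milne}. This picture has been justified in the following situations.
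\begin{itemize}
\item For smooth boundaries, the theory goes back to \cite{BLP,BSS}. Grazing rays spoil the classical expansion in $L^\infty$ \cite{WG}. Guo and Wu \cite{GW} obtained the rate $\eps^{1/2}$ in $L^2$ for $C^3$ domains of $\RR^3$, with data having three derivatives along the boundary. A proof by the maximum principle for convex $C^3$ domains is given in \cite{DV}.
\item Ouyang and Wu \cite{OW} recently treated planar polygons with regular data. They prove an $L^\infty$ expansion with wedge layers in the convex case, and the rate $\eps^{1/2}$ in $L^2$ for all simple polygons.
\item Egger and Schlottbom \cite{ES} allow Lipschitz domains, but their in-flow data vanish with $\eps$. The limit then has zero boundary values, and (\ref{eq:beta}) plays no role.
\end{itemize}
The first two groups of results need a boundary that is smooth, apart from finitely many vertices. On a Lipschitz boundary, $n$ is only measurable and may be discontinuous everywhere. The same is then true of $\beta[g]$, even for smooth $g$. Moreover, the energy method only bounds $\|f^\eps\|_{L^2}$ by $C\eps^{-1/2}\|g\|_{L^2(\Gamma_-)}$. To our knowledge, two questions have thus remained open for Lipschitz domains:
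\begin{enumerate}
\item Is $f^\eps$ controlled by $\|g\|_{L^2(\Gamma_-)}$, uniformly in $\eps$?
\item Does $f^\eps$ converge, and is (\ref{eq:beta}) still the right boundary condition?
\end{enumerate}
We answer both in the affirmative.

\subsection{Main results and plan}

The model for Theorem \ref{th:S} below comes from numerical analysis. Gosse and Vauchelet \cite{GV} study the matrix $\calS^\eps$ which maps incoming to outgoing values in one cell of a one-dimensional grid. They decompose it as
\begin{equation}\label{eq:GV}
\calS^\eps=\calS^0+\eps\,\calS^{1,\eps}.
\end{equation}
The part $\calS^0$ is a local reflection by Knudsen layers, which carry no flux. A covector $\beta$ extracts the Maxwellian part of the incoming data. In the limit, only this part crosses the cell, with the flux of the macroscopic equation. We carry this decomposition over to a cell which is a Lipschitz domain.

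Let $\delta(x)=\mathrm{dist}(x,\pa\Omega)$. We use a norm which dominates that of $L^2(\Omega\times V)$ and also resolves the Knudsen layer:
\[
\|h\|_*^2=\sup_{r\ge\eps}\ \frac1r\int_{\{\delta<r\}\times V}h^2\,dx\,dv .
\]

\begin{theorem}\label{th:main}
Let $\Omega$ be a bounded Lipschitz domain and $g\in L^2(\Gamma_-)$. Let $\rho$ be the solution of Dirichlet's problem for Laplace's equation with data $\beta[g]\in L^2(\pa\Omega)$. With constants $c,C>0$ depending only on $\Omega$, and for $0<\eps\le1$:
\begin{itemize}
\item[(i)] $\|f^\eps\|_*\le C\|g\|_{L^2(\Gamma_-)}$;
\item[(ii)] $f^\eps\to\rho$ in $L^2(\Omega\times V)$ as $\eps\to0$;
\item[(iii)] if $|g|\le1$, there is a layer $\Phi^\eps$ made of flat Milne solutions, with $|\Phi^\eps|\le Ce^{-c\delta/\eps}$, such that
\[
\|f^\eps-\rho-\Phi^\eps\|_*+\|f^\eps-\rho\|_{L^2(\Omega\times V)}\le C\,\varpi(\eps)^{1/2}.
\]
\end{itemize}
Here $\varpi$ is the $L^1$ modulus of continuity of $g$ and $n$ along $\pa\Omega$, defined in (\ref{eq:mod}). It always tends to zero.
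\end{theorem}

One has $\varpi(\eps)=O(\eps)$ when $n$ and $g$ have bounded variation along $\pa\Omega$. The rate $\eps^{1/2}$ of \cite{GW,OW} therefore holds in every dimension, for all convex domains, Lipschitz polyhedra and $C^{1,1}$ domains. No compatibility condition at edges and no regularity in $v$ are needed. This rate is optimal, and so is the exponent $2$ in (i) (Remark \ref{rem:sharp}).

The counterpart of (\ref{eq:GV}) concerns the operator $\calS^\eps g=f^\eps|_{\Gamma_+}$. Let $\calS^0g(y,\cdot)$ be the outgoing trace of the Milne solution with data $g(y,\cdot)$. Data which do not depend on $v$ are called Maxwellian.

\begin{theorem}\label{th:S}
Let $\Omega$ be a bounded Lipschitz domain.
\begin{itemize}
\item[(i)] $\calS^0$ extends to a contraction from $L^2(\Gamma_-)$ to $L^2(\Gamma_+)$, and $\calS^\eps g\to\calS^0g$ for every $g\in L^2(\Gamma_-)$.
\item[(ii)] Let $m\in H^1(\pa\Omega)$ have harmonic extension $\rho$. Then $\calS^\eps m=m+\eps\,\calS^{1,\eps}m$, with $\|\calS^{1,\eps}m\|_{L^2(\Gamma_+)}\le C\|m\|_{H^1}$, and
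\[
\calS^{1,\eps}m\rightharpoonup-v\cdot\nabla_\tau m-\tfrac1d\,W(v\cdot n)\,\pa_n\rho\quad\mbox{weakly in }L^2(\Gamma_+).
\]
\end{itemize}
\end{theorem}

In particular, the rescaled net flux tends to $-\frac1d\pa_n\rho$. The Dirichlet-to-Neumann map thus takes the place of the exponential-fitting flux of \cite{GV}.

Theorem \ref{th:main}(i) is a kinetic version of Dahlberg's theorem \cite{Da}. Its proof adapts Savar\'e's translation method \cite{Sa} to Peierls' integral equation. Norms like $\|\cdot\|_*$ are used in homogenization by Shen \cite{Sh}, and related questions for random walks in Lipschitz domains were studied by Varopoulos \cite{Va}.

The strategy is laid out in \S\ref{sec:strat}, and the uniform estimate is proved in \S\ref{sec:unif}. Maxwellian data are handled in \S\ref{sec:max}. Knudsen layers are built in \S\ref{sec:layer}, where the proof of Theorem \ref{th:main} ends. Theorem \ref{th:S} is proved in \S\ref{sec:S}, and non-Lipschitz domains are considered in \S\ref{sec:rough}. The Appendix deals with Milne's problem.

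\begin{remark}[Notations]
We write $\|\cdot\|$ for the norm of $L^2(\Omega)$ or $L^2(\Omega\times V)$. Functions on $\Omega$ are extended by zero. The solution of (\ref{eq:kin}) is also written $f^\eps[g]$. For $\alpha\in\RR$, set $[h]_\alpha^2=\eps^{-1}\int_{\Omega\times V} e^{\alpha\delta/\eps}h^2$. For $\alpha>0$,
\begin{equation}\label{eq:norms}
[h]_{-\alpha}\le C_\alpha\|h\|_*,\qquad \|h\|_*\le[h]_\alpha,\qquad \Big|\int hh'\Big|\le\eps\,[h]_\alpha[h']_{-\alpha}.
\end{equation}
\end{remark}

\section{A strategy for proving Theorem \ref{th:main}}\label{sec:strat}

\subsection{Lipschitz graphs and harmonic functions}

Cover $\pa\Omega$ by finitely many balls $O_i$ of radius $r_0$, centered on $\pa\Omega$, with the following property. In suitable orthonormal coordinates $x=(x',x_d)$,
\[
\Omega\cap8O_i=\{x_d>\varphi_i(x')\}\cap8O_i,
\]
where $kO_i$ is the concentric ball of radius $kr_0$, and $\varphi_i$ is Lipschitz and compactly supported. In a given chart, $\ee$ is the last basis vector and $z=x_d-\varphi_i(x')$. For some $C_0\ge2$ we have $\delta\le z\le C_0\delta$ in $\Omega\cap4O_i$. Fix $h_0>0$ such that $C_0h_0\le r_0$ and $\{\delta<h_0\}\subset\bigcup O_i$.

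Let $(\theta_i)$ be a smooth partition of unity on $\pa\Omega$, subordinate to $(O_i)$. Let $g$ be extended to $\pa\Omega\times V$ in any way such that $|g|\le1$. We regard $g_i=\theta_ig$ as a function of $(x',v)$ and define
\begin{equation}\label{eq:mod}
\begin{split}
\varpi(r)=r&+\sum_i\int_V\sup_{|y'|\le r}\|g_i(\cdot+y',v)-g_i(\cdot,v)\|_{L^1(\RR^{d-1})}\,dv\\
&+\sum_i\sup_{|y'|\le r}\|\nabla\varphi_i(\cdot+y')-\nabla\varphi_i\|_{L^1(\RR^{d-1})}.
\end{split}
\end{equation}
Then $\varpi(sr)\le(1+s)\varpi(r)$, and $\varpi(r)\to0$ as $r\to0$ by dominated convergence. If $\nabla\varphi_i\in BV$ and $g_i\in L^1(V;BV)$, then $\varpi(r)=O(r)$. For a convex domain, a Lipschitz polyhedron or a $C^{1,1}$ domain, the charts can be chosen with $\nabla\varphi_i\in BV$.

Let $Nh(y)=\sup\{|h(x)|:x\in\Omega,\ |x-y|\le C_0\delta(x)\}$. By Fubini's theorem, $\|h\|_*\le C\|Nh\|_{L^2(\pa\Omega)}$. We use two classical results; see \cite{MT} for disconnected boundaries.
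\begin{itemize}
\item[(D)] For $m\in L^2(\pa\Omega)$ there is a unique harmonic function $\rho=\rho[m]$ with $N\rho\in L^2$ and non-tangential limit $m$ almost everywhere. Moreover $\|N\rho\|_{L^2}\le C\|m\|_{L^2}$ \cite{Da}.
\item[(R)] If $m\in H^1(\pa\Omega)$, then $\|N(\nabla\rho)\|_{L^2}\le C\|m\|_{H^1}$. Moreover $\nabla\rho$ has the non-tangential limit $\nabla_\tau m+(\pa_n\rho)n$ almost everywhere, and Green's formula holds \cite{JK,Ve}.
\end{itemize}

\subsection{Integral formulation}

Let $\ell(x,v)=\inf\{t>0:x-tv\notin\Omega\}$, so that $\ell\geq\delta$. Fix $v$ and apply the area formula to the projection of $\pa\Omega$ onto $v^\perp$. Almost every line parallel to $v$ meets $\pa\Omega$ at finitely many points, each with a tangent plane transverse to $v$. This gives the chord formula
\begin{equation}\label{eq:chord}
\int_{\Omega\times V}h=\int_{\Gamma_\mp}\int_0^{\ell(y,\mp v)}h(y\pm tv,v)\,dt\,d\xi .
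\end{equation}
Define
\[
Pg(x,v)=e^{-\ell/\eps}g(x-\ell v,v),\qquad \calT h(x,v)=\int_0^{\ell}e^{-t/\eps}h(x-tv,v)\,\frac{dt}\eps .
\]
Equation (\ref{eq:kin}) means $f=Pg+\calT\bar f$. Averaging in $v$ gives Peierls' equation $(1-K)\bar f=\overline{Pg}$, where
\[
K\psi(x)=\int k_\eps(x-y)\,\one_{[x,y]\subset\Omega}\,\psi(y)\,dy,\qquad k_\eps(x)=\frac{e^{-|x|/\eps}}{\eps\,|S^{d-1}|\,|x|^{d-1}}.
\]
Here $k_\eps$ is a probability density. The kernel of $K$ is symmetric and non-negative, and $K1\le1-e^{-\mathrm{diam}(\Omega)/\eps}$. Hence $1-K$ has a positivity-preserving inverse on $L^2$ and on $L^\infty$. So (\ref{eq:kin}) is uniquely solvable and satisfies the comparison principle.

If $f=Pg+\calT(\bar f+\eps h)$, integration along chords gives
\begin{equation}\label{eq:energy}
\frac\eps2\Big(\|f\|^2_{L^2(\Gamma_+)}-\|g\|_{L^2(\Gamma_-)}^2\Big)+\|f-\bar f\|^2=\eps\int_{\Omega\times V}hf .
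\end{equation}
In particular, $\calS^\eps$ is a contraction.

\begin{lemma}\label{lem:PT}
We have $[Pg]_1\le\|g\|_{L^2(\Gamma_-)}$ and $\|\calT h\|_*+\|\calT h\|_{L^2(\Gamma_+)}\le C\|h\|_*$.
\end{lemma}
\begin{proof}
The first bound follows from (\ref{eq:chord}) and $\delta\le\ell$. By Jensen's inequality, $|\calT h|^2\le\calT(h^2)$. Since $\delta$ is $1$-Lipschitz,
\[
\int_{\{\delta<r\}\times V}|\calT h|^2\le\|h\|_*^2\int_0^\infty e^{-s}(r+\eps s)\,ds\le 2r\|h\|_*^2\qquad(r\geq\eps).
\]
Finally, (\ref{eq:chord}) gives $\|\calT h\|_{L^2(\Gamma_+)}\le[h]_{-1}$, and (\ref{eq:norms}) applies.
\end{proof}

\subsection{The three steps of the proof}

We split the data into a Maxwellian part and a part that only excites damped modes (compare \cite{GV}):
\begin{equation}\label{eq:split}
\boxed{g=\beta[g]+g_0,\qquad\beta[g_0]=0.}
\end{equation}
\begin{itemize}
\item {\bf 1st step. Transmission.} A source inside $\Omega$ creates a density of size $\eps$ in the Knudsen layer, in quadratic mean. By duality, any error committed in the layer has a uniformly bounded effect on the solution.
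\item {\bf 2nd step. Maxwellian part.} Harmonic functions solve Peierls' equation up to an error confined to the layer.
\item {\bf 3rd step. Reflected part.} For $g_0$, we attach a flat Milne solution to each boundary point. The resulting function is only measurable along $\pa\Omega$. It is never differentiated, because its error is estimated in the integral formulation.
\end{itemize}

\section{A Dahlberg estimate, uniform in the mean free path}\label{sec:unif}

\subsection{The quadratic form of Peierls' equation}

For $\psi\in L^2(\Omega)$, let $\calE(\psi)=\eps^{-2}\int\psi\,(1-K)\psi$. By symmetry,
\begin{equation}\label{eq:form}
\eps^2\calE(\psi)=\frac12\iint k_\eps(x-y)\one_{[x,y]\subset\Omega}\,(\psi(x)-\psi(y))^2+\int(1-K1)\,\psi^2 .
\end{equation}

\begin{lemma}\label{lem:hardy}
For $a\in\RR^d$ and $h\ge\eps$,
\begin{equation}\label{eq:hardy}
\|\psi(\cdot+a)-\psi\|^2_{L^2(\RR^d)}\le2d\,(|a|^2+4\eps^2)\,\calE(\psi),\qquad \int_{\{\delta<h\}}\psi^2\le Ch^2\calE(\psi).
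\end{equation}
The first inequality holds in any bounded open set.
\end{lemma}
\begin{proof}
When $[x,y]\not\subset\Omega$, bound $(\psi(x)-\psi(y))^2$ by $2\psi(x)^2+2\psi(y)^2$. Then (\ref{eq:form}) gives
\[
\frac12\iint_{\RR^{2d}}k_\eps(x-y)(\psi(x)-\psi(y))^2\le2\eps^2\calE(\psi).
\]
The left side is the quadratic form of the Fourier multiplier
\[
1-\hat k_\eps(\zeta)=\int_V\frac{\eps^2(v\cdot\zeta)^2}{1+\eps^2(v\cdot\zeta)^2}\,dv\ge\frac1d\,\frac{\eps^2|\zeta|^2}{1+\eps^2|\zeta|^2}.
\]
Since $|e^{ia\cdot\zeta}-1|^2\le(|a|^2+4\eps^2)|\zeta|^2/(1+\eps^2|\zeta|^2)$, the first inequality follows.

Taking $|a|>\mathrm{diam}\,\Omega$ yields $\|\psi\|^2\le C\calE(\psi)$. This settles the second inequality for $h\ge h_0$. For $h<h_0$, the shift by $-C_0h\ee$ moves $\Omega\cap O_i\cap\{\delta<h\}$ out of $\Omega$. Apply the first inequality with this shift, and sum over $i$.
\end{proof}

\subsection{Transmission is of order $\eps$}

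The next estimate gains one power of $h$ over (\ref{eq:hardy}).

\begin{proposition}\label{prop:key}
Let $r\ge\eps$, let $F\in L^2(\Omega)$ vanish outside $\{\delta<r\}$, and let $\psi=\eps^2(1-K)^{-1}F$. Then
\begin{equation}\label{eq:key}
\boxed{\int_{\{\delta<h\}}\psi^2\le C\,h^3\,r\,\|F\|^2\qquad\mbox{for all }h\ge\eps.}
\end{equation}
\end{proposition}
\begin{proof}
We may assume $r\le1+\mathrm{diam}\,\Omega$. Replacing $F$ by $|F|$, we may also assume $F\ge0$ and $\psi\ge0$.
\begin{enumerate}
\item By (\ref{eq:hardy}), $\calE(\psi)=\int F\psi\le Cr\|F\|\calE(\psi)^{1/2}$. Hence
\begin{equation}\label{eq:Epsi}
\|\psi\|\le C\calE(\psi)^{1/2}\le Cr\|F\|.
\end{equation}
This proves (\ref{eq:key}) for $h\ge h_0$.

\item Fix a chart $O=O_i$. Take a smooth function $0\le\chi\le1$, equal to $1$ on $O$ and supported in $2O$, and put $\eta=\chi\psi$. Then $\eps^{-2}(1-K)\eta=G:=\chi F+G_1$, where
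\begin{align*}
\eps^2G_1(x)={}&\int k_\eps(x-y)\one_{[x,y]\subset\Omega}\,(\chi(x)-\chi(y))(\psi(y)-\psi(x))\,dy\\
&+\psi(x)\int k_\eps(x-y)\one_{[x,y]\subset\Omega}\,(\chi(x)-\chi(y))\,dy .
\end{align*}
The second moment of $k_\eps$ is $2\eps^2$. By Cauchy--Schwarz and (\ref{eq:form}), the first term has $L^2$ norm at most $C\eps^2\calE(\psi)^{1/2}$.

Without the indicator, the last integral would be $O(\eps^2)$, because $k_\eps$ is even. By Cauchy--Schwarz again, the indicator changes it by at most $C\eps(1-K1(x))^{1/2}$. Using (\ref{eq:form}) and (\ref{eq:Epsi}), we get $\|G_1\|\le C\calE(\psi)^{1/2}$. Therefore
\[
\|G\|\le C\|F\|,\qquad\calE(\eta)=\int\chi^2F\psi+\int G_1\eta\le C\calE(\psi)\le Cr^2\|F\|^2 .
\]

\item For $\eps\le t\le r_0$, let $\eta_t=\eta(\cdot-t\ee)$. It vanishes outside $\Omega$, and $\|\eta_t\|=\|\eta\|$. A segment contained in $\Omega\cap2O$ lies above the graph, so it stays in $\Omega$ after the shift by $t\ee$. Since $\eta\ge0$, it follows that $\int\eta_tK\eta_t\ge\int\eta K\eta$. That is,
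\[
\calE(\eta_t)\le\calE(\eta).
\]
Expanding the quadratic form and using (\ref{eq:hardy}), we find
\[
\calE(\eta-\eta_t)=\calE(\eta_t)-\calE(\eta)+2\int G\,(\eta-\eta_t)\le C\|G\|\,t\,\calE(\eta)^{1/2}\le Ctr\|F\|^2 .
\]

\item Let $\eps\le h<h_0$ and $t=C_0h$. On $\Omega\cap O\cap\{\delta<h\}$ we have $\eta=\psi$ and $\eta_t=0$. The second inequality in (\ref{eq:hardy}), applied to $\eta-\eta_t$, gives
\[
\int_{O\cap\{\delta<h\}}\psi^2\le Ch^2\calE(\eta-\eta_t)\le Ch^3r\|F\|^2 .
\]
Summing over the charts ends the proof.\qedhere
\end{enumerate}
\end{proof}

\subsection{Stability with respect to sources in the layer}

\begin{proposition}\label{prop:stab}
Let $\alpha>0$. Then $\|(1-K)^{-1}q\|_*\le C_\alpha[q]_\alpha$. If $w\in L^2(\Omega\times V)$ solves $w=\calT\bar w+D$, then $\|w\|_*\le C_\alpha[D]_\alpha$.
\end{proposition}
\begin{proof}
Let $u=(1-K)^{-1}q$ and $F=u\one_{\{\delta<r\}}$, with $r\ge\eps$. Define $\psi$ as in Proposition \ref{prop:key}. Summing (\ref{eq:key}) over $h=\eps,2\eps,3\eps,\dots$ with exponential weights gives $[\psi]_{-\alpha}\le C_\alpha\,\eps\, r^{1/2}\|F\|$. As $K$ is symmetric,
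\[
\|F\|^2=\int Fu=\eps^{-2}\int q\psi\le\eps^{-1}[q]_\alpha[\psi]_{-\alpha}\le C_\alpha r^{1/2}[q]_\alpha\|F\| .
\]
This is the first claim. For the second, note that $(1-K)\bar w=\bar D$, and use Lemma \ref{lem:PT} with (\ref{eq:norms}).
\end{proof}

Taking $D=Pg$ and $\alpha=1$ proves Theorem \ref{th:main}(i).

\section{Maxwellian data and Dirichlet's problem}\label{sec:max}

\begin{proposition}\label{prop:max}
Let $m\in H^1(\pa\Omega)$, $\rho=\rho[m]$ and $u=f^\eps[m]-\rho$. Then
\begin{equation}\label{eq:max}
\|u\|_*+\|u\|_{L^2(\Gamma_+)}\le C\eps\|m\|_{H^1}.
\end{equation}
\end{proposition}
\begin{proof}
By (R), $\|\nabla\rho\|_*\le C\|m\|_{H^1}$. On almost every chord, $\rho$ is absolutely continuous, with end values given by $m$. Thus $\rho=Pm+\calT(\rho+\eps v\cdot\nabla\rho)$, and so
\begin{equation}\label{eq:u}
u=\calT(\bar u-\eps v\cdot\nabla\rho),\qquad(1-K)\bar u=q:=-\eps\,\overline{\calT(v\cdot\nabla\rho)} .
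\end{equation}
For $t<\delta(x)$ we have $\int_Vv\cdot\nabla\rho(x-tv)\,dv=0$, since a harmonic function has no flux through a sphere. Hence
\[
|q(x)|\le\int_V\int_{\delta(x)}^{\ell(x,v)}e^{-t/\eps}|\nabla\rho(x-tv)|\,dt\,dv .
\]
In this integral $\delta(x-tv)\le2t$, so $4t\ge\delta(x)+\delta(x-tv)+t$. Minkowski's inequality then gives
\[
[q]_{1/2}\le4\eps[\nabla\rho]_{-1/2}\le C\eps\|m\|_{H^1}.
\]
Proposition \ref{prop:stab} bounds $\|\bar u\|_*$, and Lemma \ref{lem:PT} yields (\ref{eq:max}).
\end{proof}

Combining this with Theorem \ref{th:main}(i) and (D), we obtain, for all $m\in L^2(\pa\Omega)$ and $m_1\in H^1(\pa\Omega)$,
\begin{equation}\label{eq:Kfunc}
\|f^\eps[m]-\rho[m]\|_*\le C\big(\|m-m_1\|_{L^2}+\eps\|m_1\|_{H^1}\big).
\end{equation}

\section{Knudsen layers along a Lipschitz graph}\label{sec:layer}

\subsection{The half-space problem}

Let $\nu$ be a unit vector and $\mu=v\cdot\nu$. We write $v_\tau=v-\mu\nu$. Milne's problem is
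\begin{equation}\label{eq:milne}
\mu\,\pa_YM+M-\overline M=0\ \ (Y>0),\qquad M(0,v)=g(v)\ \ (\mu>0).
\end{equation}
The facts below are essentially classical \cite{BLP,BSS,Ch}. They are proved in the Appendix, in the form we need.

\begin{proposition}\label{prop:milne}
There are $c\in(0,\frac12]$, $C>0$ and a bounded function $W>0$, depending only on $d$, with the following properties. For $|g|\le1$, problem (\ref{eq:milne}) has a unique bounded solution $M=\beta+\Phi$, where:
\begin{itemize}
\item[(a)] $\beta=\int_{\mu>0}W(\mu)g\,\mu\,dv$, and $\int_{\mu>0}W(\mu)\mu\,dv=1$;
\item[(b)] $|\Phi|\le Ce^{-cY}$, the function $b=\overline\Phi$ is continuous, and $\int_0^\infty(1+Y)\,|db|\le C$;
\item[(c)] for two pairs $(g,\nu)$ and $(\tilde g,\tilde\nu)$,
\[
|\beta-\tilde\beta|+e^{cY}|b(Y)-\tilde b(Y)|\le C\big(\|g-\tilde g\|_{L^1(V)}+|\nu-\tilde\nu|\big);
\]
\item[(d)] $\int_0^\infty\overline{v\Phi}\,dY=\int_{\mu>0}v_\tau\,g\,\mu\,dv$.
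\end{itemize}
\end{proposition}

\subsection{Construction of the layer}

Fix a chart $O=O_i$ and drop the index $i$. So $g$ stands for $g_i$, with $|g|\le1$, and $g_0=g-\beta[g]$. Put
\[
p=\nabla\varphi,\qquad J=\sqrt{1+|p|^2},\qquad a(x',v)=v_d-p(x')\cdot v' .
\]
The inner normal is $\nu=(-p,1)/J$, so that $a=J\mu$. Let $\Phi_{x'}$ and $b_{x'}$ be given by Proposition \ref{prop:milne} for the pair $(g(x',\cdot),\nu(x'))$. With $Z=z/\eps$, define
\[
\Phi^\eps(x,v)=\Phi_{x'}\big(Z/J(x'),v\big)\ \mbox{ in }\Omega\cap4O,\qquad\Phi^\eps=0\ \mbox{ elsewhere}.
\]
Let $b^\eps=\overline{\Phi^\eps}$. In $\Omega\cap4O$ we have $b^\eps=B(x',Z)$, where $B(x',Z)=b_{x'}(Z/J(x'))$.

After decreasing $c$, we have $|\Phi^\eps|\le Ce^{-c\delta/\eps}$ in $\Omega$ and $|\Phi^\eps|\le Ce^{-cr_0/\eps}$ outside $2O$. By (b), $B(x',\cdot)$ has uniformly bounded variation. By (b) and (c),
\begin{equation}\label{eq:Blip}
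\begin{split}
|\beta[g](x')-\beta[g](y')|&+\int_0^\infty|B(x',Z)-B(y',Z)|\,dZ\\
&\le C\big(\|g(x',\cdot)-g(y',\cdot)\|_{L^1(V)}+|p(x')-p(y')|\big).
\end{split}
\end{equation}
Here the moment $\int Y|db|$ accounts for the change in the factor $J$.

\begin{lemma}\label{lem:D}
The defect $D=Pg_0+\calT b^\eps-\Phi^\eps$ satisfies $[D]_c\le C\varpi(\eps)^{1/2}$.
\end{lemma}
\begin{proof}
Since $\delta$ is $1$-Lipschitz, $\delta\le\ell$ and $c\le\frac12$, we have $|D|\le Ce^{-c\delta/\eps}$. It is therefore enough to prove
\begin{equation}\label{eq:L1}
\int_{\Omega\times V}|D|\le C\eps\,\varpi(\eps).
\end{equation}
Terms of size $e^{-cr_0/\eps}$ are harmless, because $\varpi(\eps)\geq\eps$. So we may discard the points $x\notin3O$, and the flights longer than $r_0$. The remaining flights take place in $4O$, where $\Omega$ is the region above the graph.
\begin{enumerate}
\item Fix $v$ and $s>0$. For almost every $x'$, the rescaled height of $x-\eps tv$ above the graph is $Z-A(t)$, where
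\[
A(t)=\int_0^ta(x'-\eps t'v',v)\,dt' .
\]
Its flat counterpart is $A_0(t)=t\,a(x',v)$. Neither function depends on $Z$. On $[0,s]$,
\[
|A-A_0|\le\Delta:=\int_0^s|p(x'-\eps tv')-p(x')|\,dt .
\]
The maxima $A^*$ and $A_0^*$ of $A$ and $A_0$ on $[0,s]$ thus differ by at most $\Delta$.

\item For $Z\le A^*$, let $t(Z)$ be the first time at which $A=Z$. Define
\[
X=\begin{cases}B(x'-\eps sv',Z-A(s)),&Z>A^*,\\ g_0(x'-\eps t(Z)v',v),&Z\le A^*,\end{cases}
\qquad
X_0=\begin{cases}B(x',Z-A_0(s)),&Z>A_0^*,\\ g_0(x',v),&Z\le A_0^*.\end{cases}
\]
Up to the discarded terms, $Pg_0+\calT b^\eps=\int_0^\infty e^{-s}X\,ds$. Integrating (\ref{eq:milne}) along characteristics gives $\Phi^\eps=\int_0^\infty e^{-s}X_0\,ds$.

\item We now integrate $|X-X_0|$ in $Z$.
\begin{itemize}
\item The interval between $A^*$ and $A_0^*$ contributes at most $C\Delta$.
\item Above both maxima, first replace $x'-\eps sv'$ by $x'$, and then $A(s)$ by $A_0(s)$. The second replacement costs at most $C\Delta$, since $B(x',\cdot)$ has bounded variation.
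\item Below both maxima, $A(t(Z))=Z$ and $A$ is Lipschitz. So the image of $dZ$ under $t(\cdot)$ is at most $C\,dt$.
\end{itemize}
Altogether,
\begin{align*}
\int_0^\infty|X-X_0|\,dZ\le C\Delta&+\int_0^\infty|B(x'-\eps sv',Z)-B(x',Z)|\,dZ\\
&+C\int_0^s|g_0(x'-\eps tv',v)-g_0(x',v)|\,dt .
\end{align*}

\item By (\ref{eq:Blip}) and (\ref{eq:mod}), the integral of the right side in $(x',v)$ is at most
\[
C(1+s)\varpi(\eps s)\le C(1+s)^2\varpi(\eps).
\]
Integrate against $e^{-s}ds$ and use $dx=\eps\,dx'dZ$. This gives (\ref{eq:L1}).\qedhere
\end{enumerate}
\end{proof}

\subsection{Passage to the diffusive limit}

\begin{proof}[Proof of Theorem \ref{th:main}(ii) and (iii)]
For (iii), by linearity it suffices to treat each $g_i$ and to add up the layers. We keep the notation above and use the splitting (\ref{eq:split}).

The function $w=f^\eps[g_0]-\Phi^\eps$ solves $w=\calT\bar w+D$. By Proposition \ref{prop:stab} and Lemma \ref{lem:D},
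\begin{equation}\label{eq:w}
\|f^\eps[g_0]-\Phi^\eps\|_*\le C\varpi(\eps)^{1/2}.
\end{equation}
Next let $m=\beta[g]$. Then $|m|\le1$, and (\ref{eq:Blip}) gives
\[
\|m(\cdot+y')-m\|_{L^2}^2\le2\|m(\cdot+y')-m\|_{L^1}\le C\varpi(\eps)\qquad\mbox{for }|y'|\le\eps .
\]
Let $m_1$ be a mollification of $m$ in $x'$, at a scale equal to a small fixed multiple of $\eps$. Then $\|m-m_1\|_{L^2}+\eps\|m_1\|_{H^1}\le C\varpi(\eps)^{1/2}$. Adding (\ref{eq:Kfunc}) and (\ref{eq:w}) bounds $\|f^\eps-\rho-\Phi^\eps\|_*$. Since $\|\Phi^\eps\|\le C\eps^{1/2}$, this proves (iii).

As $\varpi(\eps)\to0$, statement (ii) holds for bounded data, which are dense in $L^2(\Gamma_-)$. The maps $g\mapsto f^\eps$ are uniformly bounded into $L^2(\Omega\times V)$, by (i). The map $g\mapsto\rho[\beta[g]]$ is bounded, by (D) and the boundedness of $W$. Hence (ii) holds for all $g$.
\end{proof}

\begin{remark}\label{rem:sharp}
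The rate $\eps^{1/2}$ cannot be improved when a layer is present. If $|g|\le1$, then $|f^\eps(y+\eps sv,v)-g(y,v)|\le2s$ along chords, while $\rho(y+\eps sv)\to\beta[g](y)$. By (\ref{eq:chord}) and Fatou's lemma,
\[
\liminf_{\eps\to0}\ \eps^{-1}\|f^\eps-\rho\|^2\ge\frac16\int_{\Gamma_-}|g-\beta[g]|^3\,d\xi .
\]
The exponent $2$ is sharp in the class of Lipschitz domains. Suppose that $\|f^\eps\|_{L^1}\le C\|g\|_{L^s(\Gamma_-)}$ uniformly in $\eps$, for some $1<s<2$. By (ii) and duality, the solution of $-\Delta U=1$, $U|_{\pa\Omega}=0$ satisfies $\pa_nU\in L^{s'}(\pa\Omega)$. But $|\pa_nU|\simeq r^{\pi/\theta-1}$ near a re-entrant planar corner of angle $\theta$. This is not in $L^{s'}$ when $\theta$ is close to $2\pi$.
\end{remark}

\section{Decomposition of the scattering operator}\label{sec:S}

This section proves Theorem \ref{th:S}. Every bounded $g$ is the sum of a Maxwellian and of finitely many multiples of functions $g_0$ as in \S\ref{sec:layer}. We treat these two types separately.

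\subsection{The reflection $\calS^0$}

The operators $\calS^\eps$ are contractions, so it suffices to prove (i) for bounded data. For Maxwellians, $\calS^0m=m$. The convergence then follows from (\ref{eq:max}) and the density of $H^1(\pa\Omega)$ in $L^2(\pa\Omega)$.

For $g_0$, write $f^\eps[g_0]=Pg_0+\calT b^\eps+\calT\bar w$. The last term tends to zero in $L^2(\Gamma_+)$, by (\ref{eq:w}) and Lemma \ref{lem:PT}. The other two are uniformly bounded. Almost everywhere on $\Gamma_+$ we have $\ell>0$, so $Pg_0\to0$. Outside $3O$, $\calT b^\eps\to0$ as well.

At a boundary point of $3O$, for fixed $(s,v)$ and small $\eps$, the integrand of $\calT b^\eps$ is $e^{-s}B(x'-\eps sv',-A(s))$. Wherever $\varphi$ is differentiable, $A(s)\to s\,a(x',v)$. Moreover, the translates of $g$ and $p$ converge in $L^1$. By Proposition \ref{prop:milne}(b) and (c), this integrand converges in measure to $e^{-s}b_{x'}(s|\mu|)$. Dominated convergence gives
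\[
\calT b^\eps\to\int_0^\infty e^{-s}b_{x'}(s|\mu|)\,ds=\Phi_{x'}(0,v)=\calS^0g_0\quad\mbox{in }L^2(\Gamma_+).
\]

\subsection{Emergence of the Dirichlet-to-Neumann map}

Let $m$, $\rho$ and $u$ be as in Proposition \ref{prop:max}. Then $\calS^{1,\eps}m=\eps^{-1}u|_{\Gamma_+}$, and the bound in (ii) is (\ref{eq:max}). It remains to show that, for a dense set of $g$,
\begin{equation}\label{eq:I}
I_\eps(g):=\frac1\eps\int_{\Gamma_-}g(y,v)\,u(y,-v)\,d\xi\ \longrightarrow\ \int_{\Gamma_-}g\,v\cdot\nabla_\tau m\,d\xi-\frac1d\int_{\pa\Omega}\beta[g]\,\pa_n\rho\,d\sigma .
\end{equation}
\begin{enumerate}
\item Let $g=\theta(y)$, with $\theta\in C^\infty(\RR^d)$. By (\ref{eq:u}), $u$ vanishes on $\Gamma_-$, and
\[
\eps^{-1}(u-\bar u)=-v\cdot\nabla\rho-v\cdot\nabla u .
\]
The left side is bounded in $L^2$, by (\ref{eq:energy}). Since $u\to0$, it converges weakly to $-v\cdot\nabla\rho$. The same equation gives $\overline{v\cdot\nabla u}=0$. Integrating along chords,
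\[
I_\eps(\theta)=\frac1\eps\int_{\Omega\times V}(u-\bar u)\,v\cdot\nabla\theta\to-\frac1d\int_\Omega\nabla\rho\cdot\nabla\theta=-\frac1d\int_{\pa\Omega}\theta\,\pa_n\rho\,d\sigma .
\]
This is (\ref{eq:I}) for $\theta$. By density, it holds for all Maxwellians.

\item Let $g=g_0$. By (\ref{eq:u}) and (\ref{eq:chord}),
\[
I_\eps(g_0)=\eps^{-2}\int_\Omega\bar u\,\overline{Pg_0}+\eps^{-1}\int_{\Omega\times V}Pg_0\;v\cdot\nabla\rho .
\]
Insert $\overline{Pg_0}=(1-K)b^\eps+\bar D$. The adjoint of $\calT$ is obtained by reversing $v$. So (\ref{eq:u}) gives
\[
\int_\Omega\bar u\,(1-K)b^\eps=\int_\Omega q\,b^\eps=\eps\int_{\Omega\times V}(\calT b^\eps)\,v\cdot\nabla\rho .
\]
Consequently,
\[
I_\eps(g_0)=\eps^{-2}\int_\Omega\bar u\,\bar D+\eps^{-1}\int_{\Omega\times V}(\Phi^\eps+D)\,v\cdot\nabla\rho .
\]
By (\ref{eq:norms}), the terms containing $D$ are at most $C[D]_c(\eps^{-1}\|u\|_*+\|\nabla\rho\|_*)$, which tends to zero.

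In the remaining term, write $x=y+\eps JY\ee$ with $y\in\pa\Omega$, so that $dx=\eps\,d\sigma\,dY$. The integrand is dominated by $Ce^{-cY}N(\nabla\rho)(y)$. By (R) and Proposition \ref{prop:milne}(d),
\[
I_\eps(g_0)\to\int_{\pa\Omega}\nabla\rho\cdot\int_0^\infty\overline{v\Phi_{x'}}\,dY\,d\sigma=\int_{\Gamma_-}g_0\,v\cdot\nabla_\tau m\,d\xi .
\]
Since $\beta[g_0]=0$, this is (\ref{eq:I}).\qed
\end{enumerate}

\section{Diffusive limit beyond Lipschitz domains}\label{sec:rough}

The equation $f=Pg+\calT\bar f$ makes sense in any bounded open set, for bounded Borel data on $\pa\Omega\times V$. Theorem \ref{th:main} can then be applied in subdomains.

\begin{theorem}\label{th:rough}
Let $\Omega$ be any bounded open set, and let $|g|\le1$.
\begin{itemize}
\item[(i)] Every sequence $\eps\to0$ has a subsequence along which $f^\eps$ converges in $L^2(\Omega\times V)$ to a bounded harmonic function $\rho$.
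\item[(ii)] Let $\Omega'\subset\Omega$ be a Lipschitz domain. At almost every point of $E=\pa\Omega\cap\pa\Omega'$, the function $\rho$ has the non-tangential limit $\beta[g]$ from $\Omega'$. Here $\beta$ is computed with the normal of $\Omega'$.
\item[(iii)] If $\Omega\subset\RR^2$ is the interior of a rectifiable Jordan curve, the whole family converges to $\int\beta[g]\,d\omega_x$, where $\omega_x$ is harmonic measure.
\end{itemize}
\end{theorem}
\begin{proof}
(i) We have $|f^\eps|\le1$. Write $f=f^\eps$ and let $\theta\in C_c^\infty(\Omega)$. On the support of $\theta$, $(1-K)\bar f=\overline{Pg}$ is exponentially small. Hence
\[
\eps^2\calE(\theta\bar f)=\int\theta^2\bar f\,(1-K)\bar f+\frac12\iint k_\eps(x-y)\one_{[x,y]\subset\Omega}\,\bar f(x)\bar f(y)\,(\theta(x)-\theta(y))^2\le C_\theta\,\eps^2 .
\]
By Lemma \ref{lem:hardy} and the Riesz--Kolmogorov criterion, a subsequence of $\bar f$ converges in $L^2_{\rm loc}$. Being bounded, it converges in $L^2(\Omega)$. Then $f=Pg+\calT\bar f$ has the same limit $\rho$. Finally, $\eps^{-2}(1-K)\theta\to-\frac1d\Delta\theta$ uniformly, so $\rho$ is harmonic.

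(ii) In $\Omega'$, $f^\eps$ solves (\ref{eq:kin}) with in-flow data equal to $g$ on $E$, and bounded by $1$ elsewhere. It thus lies between the solutions in $\Omega'$ with data $g\one_E\pm\one_{\pa\Omega'\setminus E}$. By Theorem \ref{th:main}(ii), these converge to two harmonic functions. Both have the non-tangential limit $\beta[g]$ almost everywhere on $E$.

(iii) We use the following classical facts \cite[Chap.~VI]{GM}.
\begin{itemize}
\item Almost every point of the curve is a tangent point, and the vertex of a cone contained in $\Omega$.
\item Such vertices are covered by the boundaries of countably many Lipschitz subdomains, which are unions of cones.
\item By the theorem of F.~and M.~Riesz, harmonic measure and arc length have the same null sets. A bounded harmonic function is the integral against $\omega_x$ of its non-tangential limits, which exist almost everywhere.
\end{itemize}
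By (ii), these limits equal $\beta[g]$ for every subsequential limit $\rho$. So $\rho$ is unique.
\end{proof}

\section{Conclusion and perspectives}

Milne's boundary condition is valid in all Lipschitz domains and for all square integrable data. No analysis of edges or vertices is required. The geometry enters the uniform estimate through one fact: a segment above a graph stays above it when shifted upwards.

Two limitations should be stated.
\begin{itemize}
\item Our estimates are in quadratic mean. We make no claim in $L^\infty$, where corners produce the wedge layers of \cite{OW}.
\item We used isotropic scattering and a constant cross-section, which make Peierls' kernel scalar and, apart from the visibility factor, translation invariant. General collision operators are not covered, and neither is the Fokker--Planck operator considered in \cite{GV}.
\end{itemize}

\appendix
\section{Some properties of Milne's problem}

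\begin{proof}[Proof of Proposition \ref{prop:milne}]
Let $k$ be the law of $s\mu$ under $e^{-s}ds\,dv$. It is symmetric and absolutely continuous, and $k((Y,\infty))\le e^{-Y}$. Problem (\ref{eq:milne}) is equivalent to
\begin{equation}\label{eq:WH}
\overline M=k*(\overline M\one_{Y>0})+q\ \mbox{ on }(0,\infty),\qquad q(Y)=\int_{\mu>0}g(v)e^{-Y/\mu}\,dv .
\end{equation}
The random walk with steps of law $k$ leaves the half-line almost surely. So a bounded solution is unique.
\begin{enumerate}
\item Let $\Lambda$ be the law of the first ascending ladder height of this walk, $\check\Lambda$ its reflection, and $U=\sum_{j\ge0}\Lambda^{*j}$. By \cite[Chap.~XII]{Fe}, $\Lambda$ is an absolutely continuous probability measure on $(0,\infty)$, and
\[
\delta_0-k=(\delta_0-\check\Lambda)*(\delta_0-\Lambda),\qquad\Lambda((Y,\infty))=\int k((Y+x,\infty))\,U(dx)\le Ce^{-Y}.
\]
Let $\lambda$ be the mean of $\Lambda$. Stone's renewal theorem applies to absolutely continuous laws with an exponential moment \cite[\S VII.2]{As}. It states that $U=\lambda^{-1}dx+U_1$ on $[0,\infty)$, with $\int e^{cx}|U_1|(dx)<\infty$ for some $c>0$. We take $c\le\frac12$.

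\item Let $q$ be any source with $|q|\le Le^{-Y}$. Set $Q(Y)=\int q(Y+x)\,U(dx)$, so that $|Q|\le CLe^{-Y}$. By the factorization, $U*(Q\one_{Y>0})$ solves (\ref{eq:WH}). It equals $\beta+b$, where
\begin{equation}\label{eq:b}
\beta=\frac1\lambda\int_0^\infty Q,\qquad b(Y)=-\frac1\lambda\int_Y^\infty Q+U_1*(Q\one_{Y>0})(Y).
\end{equation}
In particular,
\begin{equation}\label{eq:bq}
|\beta|+e^{cY}|b(Y)|\le CL .
\end{equation}

\item For the source in (\ref{eq:WH}), formula (\ref{eq:b}) gives (a), with $W(\mu)=\lambda^{-1}\int e^{-x/\mu}U(dx)$. The normalization follows by taking $g=1$.

The decay of $\Phi$ follows from that of $b$ along characteristics, and $b$ is continuous by (\ref{eq:WH}). Moreover $\int e^{Y/2}|q'|\,dY\le1$, so $\int e^{Y/2}|Q'|\,dY\le C$. By (\ref{eq:b}), $\int e^{cY}|db|\le C$. This proves (b).

\item Changing $g$ into $\tilde g$ changes $q$ by at most $\|g-\tilde g\|_{L^1(V)}e^{-Y}$. The function $v\mapsto e^{-Y/\mu}\one_{\mu>0}$ is monotone in $\mu$, so its gradient has $L^1(V)$ norm at most $Ce^{-Y}$. Rotating $\nu$ into $\tilde\nu$ therefore changes $q$ by at most $C|\nu-\tilde\nu|e^{-Y}$. Now (c) follows from (\ref{eq:bq}).

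\item Averaging (\ref{eq:milne}) shows that $\overline{\mu\Phi}$ is constant. It decays, so it vanishes: the layer carries no normal flux. Multiplying (\ref{eq:milne}) by $v_\tau$ and integrating gives
\[
\int_0^\infty\overline{v_\tau\Phi}\,dY=\overline{\mu v_\tau\Phi}(0).
\]
For $\mu<0$, $\Phi(0,v)$ depends only on $\mu$ and does not contribute. For $\mu>0$ it equals $g-\beta$, and the constant $\beta$ does not contribute either. This proves (d).\qedhere
\end{enumerate}
\end{proof}

\end{document}
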